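\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\nnpar}[1]{\vskip 10pt \noindent {\scshape #1}}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\adeg}{\widehat{\deg}}
\newcommand{\ach}{\widehat{\ch}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathbf G}
\newcommand{\Acr}{A_{\mathrm{cris}}}

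\title{Arithmetic Hirzebruch proportionality\\ for compact Shimura
varieties\\ of classical and exceptional type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}
\maketitle

\begin{abstract}
We compute the arithmetic Chern numbers of automorphic vector bundles on
compact Shimura varieties over arbitrary totally real fields, modulo
rational multiples of the logarithms of finitely many primes. They are
proportional to those of the compact dual, corrected by logarithmic
derivatives of Artin $L$-functions. For the types $A$, $B$, $C$ and
$D^{\RR}$ the formula is explicit, and it gives the arithmetic volume. For
the types $E_6$ and $E_7$ the same formula holds after the invariant metric
on each factor of the symmetric domain is rescaled by a constant, which we
do not determine. The proof uses no special cycles. It rests on a product
formula for line bundles on the boundary of the nef cone of the flag bundle.
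\end{abstract}

\tableofcontents

\section{Introduction}

\nnpar{The main goal.} Hirzebruch showed that the Chern numbers of a compact
quotient of a bounded symmetric domain are proportional to those of the
compact dual \cite{Hir}. This article proves an arithmetic version of his
theorem. We first fix the notation needed to state it.

Let $(\GG,D)$ be a Shimura datum with $\GG$ adjoint, $\QQ$-simple and
anisotropic. Let $X$ be a geometrically connected component of the Shimura
variety at a neat level, and $r=\dim X$. Let $k$ be a Galois number field
over which $X$ is defined and $\GG$ is split, and let $\mu$ be the Hodge
cocharacter. We consider two cases.
\begin{itemize}
\item \emph{The classical case.} The datum is of type $A$, $B$, $C$ or
$D^{\RR}$ in the sense of \cite[2.3.8]{Del}. We put $G=\GG_k$.
\item \emph{The exceptional case.} The datum is of type $E_6$ or $E_7$. We
let $G$ be the product of the simple factors of $\GG_k$ on which $\mu$ is
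not trivial.
\end{itemize}
Let $M\subset G$ be the centralizer of $\mu$ and $T\subset M$ a split
maximal torus. Let $W$ and $W_M$ be the Weyl groups, and put
$S=\Sym X^*(T)_\QQ$. A cocharacter $c$ of $T$ defines a derivation
$\partial_c$ of $S$.

A representation of $M$ with an invariant metric gives a hermitian vector
bundle on $X$ and one on the compact dual $\check X$; the conventions are in
section \ref{sec:flag}. Let $\rho>0$ be the ratio of the Chern numbers on
$X$ to those on $\check X$. A homogeneous polynomial $\Phi$ of degree $r+1$
in the Chern classes of such bundles has arithmetic degrees $\adeg_X\Phi$
and $\adeg_{\check X}\Phi$. Expressed in Chern roots, it is an element
$u\in S^{W_M}$, which we call its \emph{symbol}. Since the degree of $u$
exceeds $r$, we can write
\[
u=\sum_i P_iQ_i,\qquad Q_i\in S^{W_M},
\]
where the $P_i$ are basic $W$-invariants, each belonging to one simple factor
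of $G$.

The group $\Gal(k/\QQ)$ permutes the representations of $\GG_k$, and hence
acts on the invariant polynomials of $\GG_k$. For an invariant $P$ of degree
$d$ with isotypic components $P_\chi$, we set
\[
\mathbf LP=\sum_\chi\frac1{\chi(1)}\frac{L'(d,\chi)}{L(d,\chi)}P_\chi,
\qquad\text{and then}\qquad
\mathcal L(u)=\sum_i\int_{\check X}Q_i\,\partial_\mu(\mathbf LP_i).
\]
Here $L(s,\chi)$ is the Artin $L$-function, formed with arithmetic Frobenius
elements. Finally, we write $\Lambda_N=\sum_{p\mid N}\QQ\log p$ and
$\kappa=\gamma+\log2\pi$, where $\gamma$ is Euler's constant.

\begin{theorem}\label{thm:main}
There are an integer $N\ge1$ and a real cocharacter $c$ of the center of $M$
such that, for every $\Phi$ with symbol $u$,
\[
\frac1\rho\,\adeg_X\Phi\equiv\adeg_{\check X}\Phi+\mathcal L(u)
-\int_{\check X}\partial_cu\pmod{\Lambda_N}.
\]
In the classical case one can take $c=\kappa\mu$.
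\end{theorem}

Changing $c$ amounts to rescaling the invariant metric on each irreducible
factor of $D$. So in the exceptional case the theorem determines all
arithmetic Chern numbers in terms of one number for each such factor.

As an example, let $F$ be totally real and $m$ odd. Let $\GG$ be the special
orthogonal group of a quadratic space over $F$ of signature $(m,2)$ at a
proper subset $\Sigma$ of the real places, and definite at the others. Let
$\overline\omega$ be the product of the Hodge line bundles at the places of
$\Sigma$. For $p$ unramified in $k$, let $\pi_{p^j}(\tau,\sigma)$ be the
proportion of Frobenius elements $\phi$ above $p$ with $\phi^j\tau=\sigma$,
and put
$\ell_d(\tau,\sigma)=-\sum_{p,j\ge1}\pi_{p^j}(\tau,\sigma)\,p^{-jd}\log p$.

\begin{corollary}\label{cor:orth}
Let $h_m=\adeg(\overline{\OO}(1)^{m+1})/(2m+2)$ be the normalized height of
the split quadric of dimension $m$. Then, modulo $\Lambda_N$,
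\begin{multline*}
\frac{\adeg_X\overline\omega^{\,r+1}}{(r+1)\deg\omega^r}\equiv
|\Sigma|\Bigg(h_m-\kappa+\frac{2}{(m+1)[F:\QQ]}
\sum_{i=1}^{(m+1)/2}\frac{\zeta_F'(2i)}{\zeta_F(2i)}\Bigg)\\
+\sum_{i=1}^{(m+1)/2}\frac{2\,(m!)^2}{(m+2i)!\,(m+1-2i)!}
\sum_{\substack{\tau,\sigma\in\Sigma\\ \tau\ne\sigma}}\ell_{2i}(\tau,\sigma).
\end{multline*}
\end{corollary}

For $m=|\Sigma|=1$ this agrees with Yuan's formula for Shimura curves
\cite{Yua}. For $m=1$ and $|\Sigma|=[F:\QQ]=2$, which is outside our
hypotheses, the right hand side reproduces the formula of \cite{BBK} for
Hilbert modular surfaces.

\nnpar{Background results.} Burgos Gil, Kramer and K\"uhn \cite{BKK}
constructed arithmetic characteristic classes of automorphic bundles as a
foundation for Kudla's program and for the conjectures of Maillot and
R\"ossler \cite{MR1} and of K\"ohler \cite{Koh}. These conjectures predict
that arithmetic Chern numbers are governed by logarithmic derivatives of
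$L$-functions.

Arithmetic volumes have been computed for modular curves by Bost and by
K\"uhn \cite{Kuh}, for Shimura curves \cite{KRY,Yua}, for Hilbert modular
surfaces \cite{BBK}, for orthogonal groups over $\QQ$ \cite{Hor}, for the
Siegel threefold \cite{JP}, and for unitary groups of signature $(n-1,1)$ at
one place \cite{BH,Guo}. All these computations depend on special divisors,
which most Shimura varieties lack. A second method applies the arithmetic
Lefschetz formula to an abelian scheme \cite{MR1,Koh,MR2}. It yields
Dirichlet $L$-functions only, and it needs a moduli interpretation.

Over function fields, Feng, Yun and Zhang \cite{FYZ} proved a proportionality
theorem for moduli of shtukas of general reductive groups, using the trace
formula on the stack of bundles. Theorem \ref{thm:main} is a number field
counterpart of their result.

\nnpar{Discussion of results.} We work on the flag bundle $Y$ over $X$, of
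dimension $n$, with its line bundles $L_\lambda$. If $\lambda$ lies on a wall
of the dominant chamber, then $L_\lambda$ is nef and $L_\lambda^n=0$. At each
prime, $p$-adic Hodge theory provides a semipositive metric on $L_\lambda$.
Its energy relative to the integral model turns out to be an Euler factor of
$\mathcal L(\lambda^{n+1})$. We show that the arithmetic self-intersection
number for these metrics is zero. The upper bound holds because $Y$ has a
dense set of points of bounded height. The lower bound comes from a Wronskian
along the leaves of a foliation of $Y$. The difference of the two sides of
theorem \ref{thm:main} is therefore a polynomial in $\lambda$ that vanishes
on the walls, and this nearly determines it.

Several ideas are borrowed. That $p$-adic periods produce the Euler factors
of $L'/L$ is Colmez's insight \cite{Col}. The $p$-adic metrics are those of
\cite{PST}, and their positivity goes back to Scholze \cite{Sch}. The
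recursion that computes their energy is modelled on \cite{FYZ}. The upper
bound is in the spirit of the arithmetic Bogomolov inequality \cite{Mor}, and
the lower bound adapts Bost's method for algebraic leaves \cite{Bos}.

The result has three limitations. We do not treat non-compact Shimura
varieties, or data of type $D$ other than $D^{\RR}$. We do not compute the
rational coefficients of $\log p$ for $p\mid N$. In the exceptional case we
expect $c=\kappa\mu$ but do not prove it, so the arithmetic volume itself
remains unknown there. Since $\GG$ is semisimple, only values at $d\ge2$
occur, and nothing is claimed about Colmez's conjecture.

\nnpar{Outline of paper.} In section \ref{sec:flag} we reduce the theorem to
a statement about one polynomial. In section \ref{sec:HT} we study the
$p$-adic metrics, and in section \ref{sec:low} we bound heights from below.
Section \ref{sec:proof} contains the product formula and the proof of theorem
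\ref{thm:main}.

\section{Automorphic line bundles on the flag bundle}\label{sec:flag}

\subsection{Bundles, metrics and models}

\nnpar{General notations.} We identify $G$ with a split group over $\ZZ$. The
cocharacter $\mu$ grades its Lie algebra as
$\mathfrak g_{-1}\oplus\mathfrak m\oplus\mathfrak g_1$. The roots of $M$ are
called \emph{compact}, and those of $\mathfrak g_1$ \emph{non-compact}. We
choose positive roots that include the non-compact ones. Let $P^{\pm}$ be the
parabolic subgroup with Lie algebra $\mathfrak m\oplus\mathfrak g_{\pm1}$.
Let $B^-$ be the Borel subgroup of negative roots, and put
$B=(B^-\cap M)\exp\mathfrak g_1$.

The standard principal bundle on $X$ has an integrable connection and a
reduction $\mathcal B$ to $P^+$. These data are defined over $k$, and under
each embedding of $k$ in $\CC$ they become the same data for a conjugate
Shimura variety \cite[Ch.~III]{Mil}. A representation $V$ gives a filtered
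bundle with connection $\mathcal V$. The piece $\gr^i\mathcal V$ is attached
to the part of $V$ of $\mu$-weight $i$. We put
\[
Y=\mathcal B/B,\qquad \check X=G/P^-,\qquad \check Y=G/B^-,\qquad
n=\dim Y=\dim\check Y .
\]
Both $Y\to X$ and $\check Y\to\check X$ are flag bundles of $M$-torsors. A
character $\lambda$ of $T$ defines a line bundle $L_\lambda$ on each of $Y$
and $\check Y$. If $V$ has highest weight $\lambda$, then $L_\lambda$ is a
quotient of the top graded piece of $\mathcal V$.

\nnpar{Metrics.} Let $G_u$ be the compact form given by the Chevalley
involution, and $M_u=M(\CC)\cap G_u$. At each complex place, the Hodge
decomposition and the Cartan involution reduce the $M$-torsor on $X$ to
$M_u$. On $\check X(\CC)=G_u/M_u$ there is such a reduction too. This
defines the metrics on all our bundles, and $\overline L_\lambda$ is
multiplicative in $\lambda$.

On both $Y$ and $\check Y$, the curvature of $\overline L_\lambda$ is
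diagonal in the root directions. Its eigenvalues are positive multiples of
the numbers $\langle\lambda,\alpha^\vee\rangle$, $\alpha>0$. Hence it is
semipositive for dominant $\lambda$, and
\begin{equation}\label{eq:deg}
\frac1\rho\int_Y\lambda^n=\int_{\check Y}\lambda^n
=\text{const}\cdot\Delta(\lambda),\qquad
\Delta(\lambda)=\prod_{\alpha>0}\langle\lambda,\alpha^\vee\rangle .
\end{equation}

\nnpar{Models.} We choose $N$ such that $k$ is unramified outside $N$ and
the algebraic data above extend to smooth projective models over
$\OO_k[1/N]$. We shall enlarge $N$ finitely many times. Arithmetic degrees
\cite{GS} are divided by $[k:\QQ]$ and take values in $\RR/\Lambda_N$. For
$u\in S$ of degree $n+1$, we define $\adeg_Yu$ and $\adeg_{\check Y}u$ by
substituting $\widehat c_1(\overline L_\lambda)$ for $\lambda$. The theorem
is unaffected by enlarging $k$, or by passing to a connected finite \'etale
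cover of $X$.

\nnpar{The $L$-function term.} We choose the basic invariants in the form
$P_i=\ch_{d_i}(V_i)$, with $V_i$ an irreducible representation of one simple
factor. Here $\ch_d(V)=\sum\lambda^d/d!$, the sum running over the weights of
$V$. All $d_i$ are at least $2$, and
\begin{equation}\label{eq:dmu}
\partial_\mu\ch_d(V)=\sum_ii\,\ch_{d-1}(\gr^i\mathcal V).
\end{equation}
Every $u\in S$ of degree $n+1$ can be written as $\sum P_iQ_i$. Since the
$P_i$ form a regular sequence, the classes of the $Q_i$ in
$H^*(\check Y,\QQ)=S/(P_i)$ are unique. We define $\mathcal L(u)$ as in the
introduction, with $\check Y$ in place of $\check X$. For a place $v\mid p$
with $p\nmid N$ and Frobenius element $\phi_v$, put
\[
\mathcal L_v(u)=-\frac{[k_v:\QQ_p]}{[k:\QQ]}\log p\,\sum_i\sum_{j\ge1}
p^{-jd_i}\int_{\check Y}Q_i\,\partial_\mu(\phi_v^jP_i).
\]
The Euler factors at $p\mid N$ contribute elements of $\Lambda_N$. Hence
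$\mathcal L\equiv\sum_{v\nmid N}\mathcal L_v$, and this series converges
absolutely.

\subsection{The defect polynomial}

\begin{lemma}\label{lem:BC}
Let $\Psi$ be a polynomial of degree $n+1$ in the Chern classes of bundles
attached to representations of standard Levi subgroups of $M$, with invariant
metrics. Let $u\in S$ be its symbol. Then
\[
\adeg_Y\Psi-\adeg_Yu=\rho\,(\adeg_{\check Y}\Psi-\adeg_{\check Y}u).
\]
\end{lemma}
\begin{proof}
On $Y$ and on $\check Y$ each bundle has a filtration with quotients
$L_\lambda$. The induced metrics on the quotients differ from the standard
ones by constants, which are the same on both sides. So both differences are
integrals of invariant forms, built from curvatures and Bott--Chern forms.

The invariant forms on both spaces are the $T$-invariants in
$\bigwedge(\mathfrak g/\mathfrak t)^*$. Under this identification the
curvatures of our bundles correspond, and integrals of top forms are
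multiplied by $\rho$. The second fundamental forms of the filtrations involve
only directions in $\mathfrak m/\mathfrak t$, where the two complex
structures agree, so they correspond too. By \cite[\S4]{BC}, the Bott--Chern
forms are universal polynomials in curvatures and second fundamental forms.
The lemma follows.
\end{proof}

\begin{definition}
For $u\in S$ of degree $n+1$, the \emph{defect} is
\[
\Gamma(u)=\frac1\rho\,\adeg_Yu-\adeg_{\check Y}u-\mathcal L(u)
\in\RR/\Lambda_N .
\]
We also write $\Gamma[\lambda]=\Gamma(\lambda^{n+1})$. This is a homogeneous
polynomial in $\lambda$, with coefficients in the $\QQ$-vector space
$\RR/\Lambda_N$, and it determines $\Gamma$.
\end{definition}

\begin{lemma}\label{lem:anti}
The polynomial $\Gamma[\lambda]$ is anti-invariant under $W_M$.
\end{lemma}
\begin{proof}
Let $\alpha$ be a compact simple root. We must show that $\Gamma(u)=0$ when
$u$ is fixed by the reflection $s_\alpha$. We can then take the $Q_i$ fixed
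by $s_\alpha$. As $\mu$ is fixed too, the integrands defining $\mathcal L(u)$
are $s_\alpha$-invariant, so $\mathcal L(u)=0$.

Moreover, $u$ is a polynomial in the characters orthogonal to $\alpha$ and in
$\alpha^2=\ch_2(\mathfrak{sl}_{2,\alpha})$. So it is the symbol of a class
$\Psi$ pulled back from the base of the $\PP^1$-fibration attached to
$\alpha$. This base has arithmetic dimension $n$. Hence $\Psi$ has degree
zero on both $Y$ and $\check Y$, and lemma \ref{lem:BC} applies.
\end{proof}

Let $e$ be the product of the positive compact roots, divided by $|W_M|$. It
has degree one on the fibres of $Y\to X$, and $\partial_ce=0$ for $c$ central
in $M$. Applying lemma \ref{lem:BC} to $\Psi=\Phi e$, we see that theorem
\ref{thm:main} follows from the identity
\begin{equation}\label{eq:goal}
\Gamma[\lambda]=-\int_{\check Y}\partial_c(\lambda^{n+1})
=-(n+1)\langle\lambda,c\rangle\int_{\check Y}\lambda^n .
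\end{equation}

\section{Hodge--Tate metrics}\label{sec:HT}

\subsection{Semipositivity}

\nnpar{Results from $p$-adic Hodge theory.} Let $v$ be a place of $k$ above
$p$. A representation $V$ of $\GG$ defines a $p$-adic local system
$\mathbb V$ on $X_{k_v}$. We use the following two facts.

\begin{theorem}\label{thm:pHT}
\begin{enumerate}
\item The local system $\mathbb V$ is de Rham, and its filtered bundle with
connection is $\mathcal V$, compatibly with tensor operations.
\item Fix $V$ over $\QQ$ and a lattice in it. For almost all $v$, the
$\ZZ_p$-local system $\mathbb V$ is attached, in the sense of \cite{Fal}, to
a Fontaine--Laffaille module on the model of $X$ over $\OO_v$.
\end{enumerate}
\end{theorem}

Part 1 is \cite[Theorem 1.2]{DLLZ}. In the exceptional case, part 2 is proved
in \cite[\S7 and the appendix]{PST}. In the classical case, $\mathbb V$ is a
summand of a tensor construction on the cohomology of an abelian scheme over
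a cover of $X$, and part 2 follows from the comparison theorem of \cite{Fal}.

For almost all $v$, the lattice in part 2 is the given model of $\mathcal V$.
Indeed, its reduction is a semistable connection of degree zero \cite{LSZ}.
The model of an irreducible summand of $\mathcal V$ has stable reduction for
almost all $v$, because its graded Higgs bundle is stable in characteristic
zero. So the two lattices are homothetic on each isotypic component. They
have the same determinant there, and hence they are equal.

\nnpar{The metrics.} By part 1, the sheaf $\mathbb V\otimes\widehat\OO$ on
the pro-\'etale site has the increasing Hodge--Tate filtration, with graded
pieces $\gr^i\mathcal V\otimes\widehat\OO(-i)$. We norm
$\CC_p(1)=\Fil^1B_{\mathrm{dR}}/\Fil^2B_{\mathrm{dR}}$ by giving norm one to
$\xi=p-[p^\flat]$.

Let $\lambda$ be dominant, and let $V$ be the representation of highest
weight $\lambda$, with a lattice stable under the level at $p$. On $Y$ we
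have a surjection
$\mathbb V\otimes\widehat\OO\to
L_\lambda\otimes\widehat\OO(-\langle\lambda,\mu\rangle)$. We call the
quotient norm on $L_\lambda$ the \emph{Hodge--Tate metric}.

\begin{lemma}\label{lem:psh}
At every finite place, the Hodge--Tate metric is a semipositive
$\QQ$-model metric.
\end{lemma}
\begin{proof}
Every point of the Berkovich space of $Y_{k_v}$ has an affinoid neighborhood
$U$ on which $L_\lambda$ is trivial, and which has an affinoid perfectoid
cover $\varprojlim U_j$, with $U_j\to U$ finite \'etale, that trivializes the
local systems. On this cover the surjection is given by functions
$f_1,\dots,f_s$ without common zero. Up to a constant in $p^\QQ$, the metric
is $\|1\|=1/\max|f_i|$.

This maximum is bounded away from zero, and $\varinjlim\OO(U_j)$ is dense in
the ring of the cover. So we may replace the $f_i$ by functions on some $U_j$
without changing the maximum. On $U_j$ the metric is then the pull-back of
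the standard metric of $\OO(1)$, so it is piecewise linear and semipositive.
By taking the norm along $U_j\to U$, we see that it is $\QQ$-piecewise linear
on $U$. Semipositivity can be tested after a finite surjective pull-back.
Both properties are local, and on a projective variety they characterize
semipositive $\QQ$-model metrics \cite{GM}.
\end{proof}

Suppose now that $p\nmid N$, so that the level is $\GG(\ZZ_p)$. At a point of
$Y$, the Hodge--Tate filtration and the flag reduce the \'etale $G$-torsor to
$B^-$ over $\CC_p$. This reduction extends uniquely over $\OO_{\CC_p}$. Its
quotient $T$-torsor gives lattices $L_\lambda^{\mathrm{HT}}$ for all
$\lambda$. They are multiplicative in $\lambda$, and they induce the metrics
above when $\lambda$ is dominant.

\subsection{Comparison with the integral model}

\begin{proposition}\label{prop:local}
Fix a dominant $\lambda$. There are a constant $C$ and an ample line bundle
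$A$ on the model of $Y$ such that the following holds for almost all $v$.
\begin{enumerate}
\item The logarithms of the Hodge--Tate metric and of the model metric on
$L_\lambda$ differ by at most $C(\log p)/p$, where $|p|=1/p$.
\item The line bundle $L_\lambda^p\otimes A$ is nef on the fibre over $v$.
\item If the model metric at $v$ is replaced by the Hodge--Tate metric, the
number $\adeg_Y\lambda^{n+1}$ decreases by
$\rho\,\mathcal L_v(\lambda^{n+1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
For part 2, let $V$ be a representation over $\QQ$ that contains the highest
weight $\lambda$. Choose $A$ such that $\mathcal V\otimes A$ is globally
generated. Modulo $p$, the Fontaine--Laffaille structure gives $\mathcal V$
an increasing filtration whose graded pieces are the Frobenius pull-backs of
the $\gr^i\mathcal V$. This is compatible with the isotypic decomposition, up
to the permutation $\phi_v$. So $L_\lambda^p$ is a quotient of $\mathcal V$
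on the special fibre, which proves part 2. Parts 1 and 3 take three steps.

\nnpar{Torsion sheaves.} Consider the normal projective models over $\OO_v$
that dominate the model of $Y$ and are generically finite over it, inside a
fixed algebraic closure of the function field. Let $(\mathfrak Z,\OO)$ be
their projective limit. Its local rings are valuation rings with
algebraically closed fraction field. By a \emph{torsion sheaf} we mean a
finitely presented $\OO$-module killed by a power of $p$. Torsion sheaves
form an abelian category. Each has a resolution by two vector bundles, which
comes from one of the models.

Fix $d\ge2$ and a polynomial $Q$ of degree $n+1-d$ in line bundles on the
models. For a torsion sheaf $\mathcal F$, let $\delta(\mathcal F)$ be the
degree of the product of $Q$ with the component of degree $d$ of the
localized Chern character of $\mathcal F$ \cite[\S18.1]{Ful}. We divide by
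the degree of the model over that of $Y$. Then $\delta$ is independent of the
model and additive, and for a vector bundle $\mathcal E$ on the model of $Y$
we have
\begin{equation}\label{eq:modp}
\delta(\mathcal E/p\mathcal E)=\int_Y\ch_{d-1}(\mathcal E)\,Q .
\end{equation}

The $p$-th power map is an isomorphism $F:\OO/p^{1/p}\to\OO/p$. So $F^*$ is
exact on sheaves killed by $p^{1/p}$. We claim that for such sheaves
\begin{equation}\label{eq:frob}
\delta(F^*\mathcal F)=p^d\,\delta(\mathcal F).
\end{equation}
Indeed, $\mathcal F$ is a quotient of a sum of line bundles, and finitely
generated non-zero ideals of $\OO$ are invertible. So $\mathcal F$ is a
successive extension of sheaves $\mathcal A|_E$, with $\mathcal A$ a line
bundle and $E$ a vertical Cartier divisor. The localized Chern character of
such a sheaf is $e^{\mathcal A}(1-e^{-E})$, and $F^*$ multiplies both
$\mathcal A$ and $E$ by $p$.

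\nnpar{The Frobenius recursion.} Let $V$ be a representation over $\QQ$. Its
isotypic components $V_\iota$ over $k$ are indexed by the homomorphisms
$\iota$ from the center of $\End_\GG(V)$ to $k$, and the Galois conjugate of
$V_\iota$ by $g$ is $V_{g\iota}$. Shift the filtration of $\mathcal V$ so
that it lies in $[0,a]$, and assume $p>a+2$.

We evaluate the filtered crystal $\mathcal V$ on the rings $\Acr$ of the
absolute integral closures of the affine open subsets of the model of $X$. A
Tate twist $\mathbb L$ of $\mathbb V$ is the part of
$\Fil^a\mathcal V(\Acr)$ fixed by $\varphi_a=p^{-a}\varphi$. The cokernel of
$\mathbb L\otimes\Acr\to\mathcal V(\Acr)$ is killed by $t^a$, where $t$ is
the $p$-adic period of $\ZZ_p(1)$; see \cite[\S2]{Fal} and \cite{Tsu}.

Recall the isomorphism $\Acr/(p,\Fil^p)\cong\OO/p$. Under it, both $\theta$
and $\varphi$ become the $p$-th power map, and $\xi$ and $t$ have valuations
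$1/p$ and $1/(p-1)$. Reducing modulo $(p,\Fil^p)$ and pulling back to
$\mathfrak Z$, we get a vector bundle $\mathcal W$ over $\OO/p$, its
submodule $\mathcal N=\Fil^a\mathcal W$, and a map
$\mathbb L\otimes\OO\to\mathcal N$. Put
\[
\mathcal F=\mathcal W/\mathbb L\OO,\qquad
\mathcal F'=\mathcal N/\mathbb L\OO,\qquad
\mathcal G=F^*(\mathcal F'/\xi\mathcal F').
\]
We index the components of these sheaves by $\iota$, using the
$\OO_v$-algebra structure of $\Acr$.

The map $\varphi_a$ is an isomorphism
$F^*(\mathcal N/\xi\mathcal N)\to\mathcal W$. It fixes $\mathbb L$ and sends
the component $\iota$ to the component $\phi_v\iota$. Hence
$\mathcal G_\iota\cong\mathcal F_{\phi_v\iota}$. In particular $\mathcal G$
is killed by $p^{a/(p-1)}$. By Nakayama's lemma $\mathcal F'$ is killed by
$p^{a/(p(p-1))}$, so that $\mathcal G=F^*\mathcal F'$.

We filter $\mathcal W_\iota/\mathcal N_\iota$ by the powers of $\xi$. The
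Frobenius pull-backs of the graded pieces are the bundles
$\mathcal V_\iota/(p,\Fil^j)$ for $1\le j\le a$. As $\mathcal V_\iota$ is
flat, the class $\ch_{d-1}(\mathcal V_\iota)$ is zero in cohomology. So
\eqref{eq:dmu}, \eqref{eq:modp} and \eqref{eq:frob} give
\[
\delta(\mathcal W_\iota/\mathcal N_\iota)=-p^{-d}b_\iota,\qquad
b_\iota=\int_YQ\,\partial_\mu\ch_d(V_\iota).
\]
From the exact sequence
$0\to\mathcal F'\to\mathcal F\to\mathcal W/\mathcal N\to0$ we obtain
\[
\delta(\mathcal G_\iota)=\delta(\mathcal F_{\phi_v\iota})
=p^{-d}\bigl(\delta(\mathcal G_{\phi_v\iota})-b_{\phi_v\iota}\bigr).
\]
Iterating, we find
\begin{equation}\label{eq:rec}
\delta(\mathcal G_\iota)=-\sum_{j\ge1}p^{-jd}\,b_{\phi_v^j\iota}.
\end{equation}

\nnpar{End of the proof.} The bundle $F^*(\mathcal N/\xi\mathcal N)$ is the
reduction modulo $p$ of $\gr^a\mathcal V(\Acr)$. The latter has a filtration
with graded pieces $\gr^i\mathcal V\otimes\xi^{a-i}$. At each point it
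contains $\mathbb L\otimes\OO_{\CC_p}$ as a lattice, and it induces on that
lattice the Hodge--Tate filtration.

Suppose that $V_\iota$ is a representation of $G$, and refine this filtration
by the flag on $Y$. Then $\mathcal G_\iota$ acquires a filtration with graded
pieces $L_\nu/p^{w}L_\nu^{\mathrm{HT}}$, where $\nu$ runs over the weights of
$V_\iota$. The constant $w$ comes from the Tate twist and is independent of
$\nu$; it is $O(1/p)$. This description can be checked on points, since all
the metrics involved are model metrics.

As $\mathcal G$ is killed by $p^{a/(p-1)}$, the two metrics on $L_\nu$ differ
by $O((\log p)/p)$. Taking the adjoint representation for $V$, we obtain
part 1.

For part 3, write $\lambda^{n+1}=\sum P_iQ_i$. Let the superscript HT mean
that the line bundles are replaced by their Hodge--Tate models at $v$. Then
\[
P_iQ_i-P_i^{\mathrm{HT}}Q_i^{\mathrm{HT}}
=(P_i-P_i^{\mathrm{HT}})\,Q_i^{\mathrm{HT}}+P_i\,(Q_i-Q_i^{\mathrm{HT}}).
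\]
The last term is the degree of $\ch_{d_i}(\mathcal V_i)$ on a vertical cycle.
It vanishes by smooth and proper base change, because $\mathcal V_i$ is flat
in characteristic zero. The first term is computed by \eqref{eq:rec} with
$Q=Q_i^{\mathrm{HT}}$. The constant $p^w$ does not contribute, since
$\ch_{d_i-1}(\mathcal V_i)$ is zero in cohomology. Multiplying by
$[k_v:\QQ_p]\log p/[k:\QQ]$ and summing over $i$, we get
$\rho\,\mathcal L_v(\lambda^{n+1})$.
\end{proof}

\section{Lower bounds for heights}\label{sec:low}

Fix an ample height $h\ge2$ on $Y(\overline\QQ)$. For
$\lambda\in X^*(T)_\QQ$, let $h_\lambda$ be a height for $L_\lambda$, chosen
to be linear in $\lambda$. In this section $C$ denotes constants that are
independent of the point.

\begin{definition}
A weight $\lambda$, or more generally a line bundle on $Y$, is
\emph{almost nef} if its height is at least $-C\log h$ on $Y(\overline\QQ)$.
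\end{definition}

Nefness of the generic fibre alone gives only the lower bound
$-\varepsilon h-C_\varepsilon$, which is not enough for our purpose.

\subsection{The highest root}

\begin{lemma}\label{lem:root}
Let $Y'$ be the flag bundle over a Shimura variety $X'$, not necessarily
compact, with groups $G'$ and $B'$ as in section \ref{sec:flag}. Let
$\vartheta$ be the highest root of a non-compact simple factor of $G'$. For
every morphism $f:Y\to Y'$ over $\overline\QQ$, the line bundle
$f^*L_\vartheta$ is almost nef.
\end{lemma}

\begin{proof}
The connection trivializes the tangent bundle of the torsor $\mathcal B'$,
and identifies $\mathcal B'(\CC)$ locally with an open subset of $G'(\CC)$.
In particular, a root vector $e_{-\vartheta}$ defines an algebraic vector
field $\partial$ on $\mathcal B'$. The root $\vartheta$ is simple for $B'$.
Let $P_\vartheta\supset B'$ be the corresponding minimal parabolic subgroup.

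For $y\in Y(\overline\QQ)$, we twist $P_\vartheta/B'$ by the $B'$-torsor at
$f(y)$. This gives a projective line $\PP_y$ with an origin, whose cotangent
line is the fibre of $f^*L_\vartheta$. A frame $b$ at $f(y)$ gives a
coordinate $z$ on $\PP_y$, and the flow of $\partial$ through $b$ gives a
germ $\gamma_y:(\PP_y,0)\to Y'$. The germ does not depend on $b$, because
locally it is a fibre of $G'/B'\to G'/P_\vartheta$.

\nnpar{The germ is transcendental.} Over $\CC$, the germ extends to a disc
whose projection to $X'$ is a totally geodesic immersion of the hyperbolic
plane. Algebraic curves in $X'$ have finite area, by the Schwarz lemma. So
the disc cannot map with bounded multiplicity to an algebraic curve, and
$\gamma_y$ is not algebraic.

Fix sections $s_0,s_1,\dots$ of a line bundle $A'$ that embed $Y'$ in a
projective space. After renumbering them, $s_0(f(y))\neq0$ and
$(s_1/s_0)\circ\gamma_y$ is transcendental over $\overline\QQ(z)$.

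Let $\mathcal T$ be the tangent bundle of $\PP_y$. The spaces
$H^0(\PP_y,\mathcal T)$ form a vector bundle on $Y$, and an ample twist of it
is globally generated. So this space contains linearly independent vectors
$w_0,w_1$ for which the normalized sum over all places of
$\log\max_j\|w_j\|_v$ is at most $Ch(y)$.

For $m\ge1$, consider the $R=(m+1)^2$ formal sections
\[
\sigma_{ij}=s_0^{m-i}s_1^i\,w_0^{m-j}w_1^j\qquad(0\le i,j\le m)
\]
of $(\gamma_y^*A'\otimes\mathcal T)^m$. They are linearly independent. Let
$k_1<\dots<k_R$ be the orders of vanishing at the origin of the non-zero
elements of their span. Then $K=\sum k_a$ is at least $R(R-1)/2$.

In finitely many affine charts of $\mathcal B'\times\mathbb A^1$, these
elements are polynomials of degree $O(m)$, restricted to a trajectory of the
nowhere vanishing field $\partial+\partial_z$. The order of a non-zero such
restriction is bounded by a fixed polynomial in $m$, uniformly in the
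trajectory \cite[Theorem 1]{Gab}. Hence $\log k_R\le C\log(m+1)$.

\nnpar{The Wronskian.} The determinant
\[
\mathbf w=\det\Bigl(\frac1{k_a!}\frac{d^{k_a}\sigma_{ij}}{dz^{k_a}}(0)\Bigr)
\]
is a non-zero element of the fibre at the origin of
$(A'\otimes\mathcal T)^{mR}\otimes L_\vartheta^K$. It is independent of the
coordinate and of the trivializations.

We can therefore estimate it at each place in a suitable frame. Since $Y$ is
projective, the frame can be taken in a fixed bounded set, and integral at
almost all places. At a finite place, an entry in row $a$ is bounded by
\[
C_v^{k_a+m}\,|k_a!|_v^{-1}\max_j\|w_j\|_v^m,
\]
where $C_v=1$ for almost all $v$, because $\partial$ is integral there. At an
infinite place, Cauchy's inequality on a disc of fixed radius gives the same
bound without the factorial.

Write $h_\vartheta$ for the height of $f^*L_\vartheta$. The product formula
now gives
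\[
K\,h_\vartheta(y)\ge-CRm\,h(y)-\sum_a\log k_a!-CK-\log R! .
\]
Dividing by $K$, we get $h_\vartheta(y)\ge-Ch(y)/m-C\log(m+1)$. It remains to
take $m=\lceil h(y)\rceil$.
\end{proof}

\subsection{The cone of almost nef weights}

\begin{lemma}\label{lem:cone}
Let $\nu_1,\dots,\nu_s$ be $M$-dominant almost nef weights. Then every
$M$-dominant weight $\lambda$ in the convex cone spanned by the orbits
$W_M\nu_i$ is almost nef.
\end{lemma}
\begin{proof}
We use the standard argument of reduction theory. Let $\beta$ be the sum of
the positive compact roots, so that $L_\beta$ is ample on the fibres of
$Y\to X$. Given $y$, choose $y_0$ in the same fibre such that
$h_\beta(y_0)\le h_\beta(y)$ and $h_\beta(y_0)$ is within $1$ of the infimum
on that fibre. Then $h(y_0)\le Ch(y)$.

Let $\alpha$ be a compact simple root. On the $\PP^1$ of type $\alpha$
through $y_0$, the difference $h_\beta-h_\alpha$ is constant up to $O(1)$.
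The height of this $\PP^1$ with respect to $L_\alpha$ is bounded, because the
Deligne pairing $\langle L_\alpha,L_\alpha\rangle$ of a smooth conic bundle
is torsion. By Zhang's inequality, recalled in \eqref{eq:zhang} below, this
$\PP^1$ has a point where $h_\alpha\le C$. It follows that
$h_\alpha(y_0)\le C$.

Every element of $W_M\nu_i$ is obtained from $\nu_i$ by subtracting a
non-negative combination of compact simple roots. Hence
$h_\lambda(y_0)\ge-C\log h(y)$.

We may assume that $\lambda$ is integral. The fibre of $L_\lambda$ at $y$ is
a quotient of the fibre of the bundle attached to the representation of $M$
of highest weight $\lambda$. The flag $y_0$ filters this fibre, with graded
pieces $L_{\lambda',y_0}$, where $\lambda'$ runs over the weights. One of
these pieces maps non-trivially to $L_{\lambda,y}$, with bounded norms. Hence
$h_\lambda(y)\ge h_{\lambda'}(y_0)-C\ge h_\lambda(y_0)-C$.
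\end{proof}

\nnpar{An abelian scheme.} In the classical case, we choose a Hodge type
datum with adjoint datum $(\GG,D)$ as in \cite[2.3.10]{Del}. Each irreducible
constituent of its symplectic representation is non-trivial on at most one
simple factor. The constituents on a given factor are the standard
representation and its dual in type $A$, the spin representation in type $B$,
the standard representation in type $C$, and both half-spin representations
in type $D^\RR$.

After passing to a finite \'etale cover and an isogeny, we obtain a
principally polarized abelian scheme with level structure over $X$. Let $H$
be its first de Rham cohomology, and $\mathbb E\subset H$ its Hodge bundle.
The characters of the Hodge type group give torsion line bundles on $X$. We
may therefore regard the weights of $\mathbb E$ as elements of $X^*(T)_\QQ$.

\begin{proposition}\label{prop:dense}
Let $\alpha$ be a non-compact simple root. The dominant almost nef weights
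orthogonal to $\alpha$ are Zariski dense in the hyperplane $\alpha^\perp$.
\end{proposition}
\begin{proof}
In the classical case, let $\nu$ be the highest weight of an irreducible
summand of $\mathbb E$. On $Y$, the bundle $\mathbb E$ has a full flag whose
last quotient is $L_\nu$. This defines a morphism to the flag bundle of a
Siegel modular variety, under which $L_\vartheta$ pulls back to $L_{2\nu}$.
By lemma \ref{lem:root}, the weight $\nu$ is almost nef.

On a non-compact factor, the weights of $\mathbb E$ are as follows in
standard coordinates:
\begin{align*}
&e_1,\dots,e_a,\,-e_{a+1},\dots,-e_{a+b}
&&\text{in type $A$ with signature $(a,b)$},\\
&e_1,\dots,e_g&&\text{in type $C$},\\
&\tfrac12(1,\pm1,\dots,\pm1)&&\text{in types $B$ and $D^\RR$}.
\end{align*}
In each case their cone contains the fundamental weights. On a compact
factor, the cone of a non-zero Weyl orbit is the whole space. By lemma
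\ref{lem:cone}, all dominant weights are almost nef.

In the exceptional case, $W_M$ is transitive on the non-compact roots of each
factor. By lemma \ref{lem:root} with $Y'=Y$, and lemma \ref{lem:cone}, the
dominant weights in the cone of the non-compact roots are almost nef. Let
$\mathcal C$ be the cone spanned by the non-compact roots orthogonal to
$\alpha$.

In the factor containing $\alpha$, the roots orthogonal to $\alpha$ form an
irreducible system of corank one, namely $A_5$ or $D_6$. This system contains
non-compact roots, because the real rank is at least two, and so it is
spanned by them. The other factors are also spanned by their non-compact
roots. Hence $\mathcal C$ has non-empty interior in $\alpha^\perp$.

The cone $\mathcal C$ is stable under the reflections in the compact simple
roots orthogonal to $\alpha$. For any other simple root $\alpha'$, either
$\alpha'$ or $\alpha+\alpha'$ is a non-compact root. Two non-compact roots
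have non-negative inner product, since their sum is not a root. So
$\mathcal C$ pairs non-negatively with $\alpha'$. Therefore $\mathcal C$ is a
finite union of reflected copies of its dominant part, and that part has
non-empty interior in $\alpha^\perp$.
\end{proof}

\section{Proof of the proportionality theorem}\label{sec:proof}

\subsection{The product formula on the walls}

Let $\overline J$ be an ample $\QQ$-line bundle with a semipositive adelic
metric on a projective variety of dimension $n$. Zhang's inequalities
\cite[Theorem 1.10]{Zha} state that
\begin{equation}\label{eq:zhang}
\inf h_{\overline J}\ \le\ \frac{\adeg\,\overline J^{\,n+1}}{(n+1)\deg J^n}
\ \le\ \operatorname{ess\,min}h_{\overline J}.
\end{equation}

\begin{proposition}\label{prop:wall}
Let $\lambda$ be dominant, almost nef, and orthogonal to a simple root. After
enlarging $N$, we have $\Gamma[\lambda]=0$.
\end{proposition}
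\begin{proof}
We enlarge $N$ so that proposition \ref{prop:local} holds for all
$v\nmid N$. Give $A$ a semipositive model metric at the places dividing $N$
and a positive metric at infinity. We may assume $h=h_{\overline A}$.

For an integer $x\ge N+2$, let $\overline L(x)$ be $L_\lambda$ with the
following metrics: the invariant metric at infinity, the Hodge--Tate metric
above the primes $p\le x$, and the model metric above the other primes. Put
$\overline J=\overline L(x)+\frac1x\overline A$. This bundle is ample. It is
semipositive at every place, by lemma \ref{lem:psh} and part 2 of
proposition \ref{prop:local}.

Part 1 of that proposition and the bound
$\sum_{p\le x}(\log p)/p=O(\log x)$ give
$h_{\overline L(x)}=h_\lambda+O(\log x)$. Since $\lambda$ is almost nef,
\[
h_{\overline J}\ge\frac hx-C\log h-C\log x\ge-C'\log x .
\]
On the other hand, $Y$ has a Zariski dense set of points on which $h$ is
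bounded, and on this set $h_{\overline J}\le C\log x$. By \eqref{eq:deg} we
have $\deg L_\lambda^n=0$, so that $\deg J^n=O(1/x)$. Thus \eqref{eq:zhang}
yields
\[
\adeg\,\overline J^{\,n+1}=O\Bigl(\frac{\log x}x\Bigr).
\]

The mixed numbers $\adeg(\overline L(x)^i\,\overline A^{\,n+1-i})$ are
$O(\log x)$. Indeed, changing the metric at $v\nmid N$ changes them by the
integral of a function of size $O((\log p)/p)$ against mixed Monge--Amp\`ere
measures. These measures have bounded total variation, because
$L_\lambda^{\mathrm{HT}}$, $L_\lambda\otimes A$ and $A$ are semipositive at
$v$. Hence $\adeg\,\overline L(x)^{n+1}$ tends to zero as $x\to\infty$.

Let $a_0\in\RR$ be the self-intersection number for the Hodge--Tate metrics
at the places dividing $N$ and the model metrics at the other finite places.
By part 3 of proposition \ref{prop:local}, we have just shown that
$a_0=\rho\sum_{v\nmid N}\mathcal L_v(\lambda^{n+1})$. The Hodge--Tate metrics
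are $\QQ$-model metrics, so $a_0\equiv\adeg_Y\lambda^{n+1}$ modulo
$\Lambda_N$.

Finally, $\adeg_{\check Y}\lambda^{n+1}=0$, because on $\check Y$ the
hermitian bundle $\overline L_\lambda$ is pulled back from a flag variety of
smaller dimension. Therefore $\Gamma[\lambda]=0$.
\end{proof}

Finitely many points suffice to test whether a polynomial of degree $n+1$
vanishes on a hyperplane. So propositions \ref{prop:dense} and
\ref{prop:wall} and lemma \ref{lem:anti} have the following consequence.

\begin{corollary}\label{cor:walls}
For a suitable $N$, the polynomial $\Gamma[\lambda]$ vanishes on
$\alpha^\perp$ for every simple root $\alpha$. \hfill$\square$
\end{corollary}

In the remaining arguments we may compose $\Gamma$ with a $\QQ$-linear form
on $\RR/\Lambda_N$, and so treat it as a polynomial with rational
coefficients.

\subsection{The exceptional case}

Every positive root is conjugate under $W_M$, up to sign, to a simple root.
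By lemma \ref{lem:anti} and corollary \ref{cor:walls}, the polynomial
$\Gamma[\lambda]$ vanishes on all root hyperplanes. It is therefore divisible
by $\Delta(\lambda)$, which has degree $n$. The quotient is a linear form,
and it is $W_M$-invariant by lemma \ref{lem:anti}. In view of
\eqref{eq:deg}, this is \eqref{eq:goal}. \hfill$\square$

\subsection{The classical case}

\nnpar{The second Chern character.} We give $H$ the Hodge metric defined by
the algebraic polarization on de Rham cohomology. For an elliptic curve this
means $\|\eta\|^2=\frac1{2\pi}|\int\eta\wedge\overline\eta|$. We use the
following case of the theorem of Maillot--R\"ossler and K\"ohler
\cite{MR1,Koh,MR2}, which rests on the arithmetic Lefschetz formula
\cite{Tan}. For every arithmetic class $\widehat Q$ of complementary degree,
with underlying class $Q$,
\begin{equation}\label{eq:MR}
\adeg_Y\bigl(\ach_2(\overline{\mathbb E}\oplus\overline{\mathbb E}^\vee)\,
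\widehat Q\bigr)\equiv
-\Bigl(\frac{\zeta'(-1)}{\zeta(-1)}+\frac12\Bigr)\int_Yc_1(\mathbb E)\,Q .
\end{equation}

On the compact dual, $H$ is a trivial hermitian bundle with quotient
$\mathbb E$ and subbundle $\mathbb E^\vee$. The Bott--Chern form of $\ch_2$
for this sequence is a universal multiple of the trace of the square of the
second fundamental form, and hence of $c_1(\overline{\mathbb E})$. The
constant is fixed by the formula $\adeg\,\overline\OO(1)^2=1/2$ on $\PP^1$.
Thus
\begin{equation}\label{eq:dual}
\adeg_{\check Y}\bigl(\ach_2(\overline{\mathbb E}\oplus
\overline{\mathbb E}^\vee)\,\widehat Q\bigr)\equiv
\frac12\int_{\check Y}c_1(\mathbb E)\,Q .
\end{equation}

Although $\mathbb E$ is not attached to the adjoint group, the class on the
left of these formulas is. To see this, decompose $H$ orthogonally as
$\bigoplus H_j\otimes Z_j$, with $H_j$ an irreducible flat bundle and $Z_j$
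constant. The hermitian bundles $Z_j$ and $\det H_j$ come from the base,
possibly after a finite cover. Hence
\[
\ach_2(\gr H)=\sum_j\frac{\operatorname{rk}Z_j}{2\operatorname{rk}H_j}\,
\ach_2(\gr\End H_j),
\]
and each $\End H_j$ is attached to a representation of $G$. So lemma
\ref{lem:BC} applies.

The symbol of this class is $q=\frac12\sum\nu^2$, summed over the weights of
$H$. It is a positive definite quadratic form, invariant under $W$ and under
the Galois group. By \eqref{eq:dmu}, we have $\partial_\mu q=c_1(\mathbb E)$.
The functional equation of the zeta function gives
$\zeta'(-1)/\zeta(-1)+\zeta'(2)/\zeta(2)=\kappa-1$. Combining this with
\eqref{eq:MR} and \eqref{eq:dual}, we find for every $Q\in S$ of degree $n-1$
\begin{equation}\label{eq:harm}
\Gamma(qQ)=\Bigl(-\frac{\zeta'(-1)}{\zeta(-1)}-1-\frac{\zeta'(2)}{\zeta(2)}
\Bigr)\int_{\check Y}Q\,\partial_\mu q
=-\kappa\int_{\check Y}\partial_\mu(qQ).
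\end{equation}

\nnpar{The reflection principle.} Put
$\Gamma_0(u)=\Gamma(u)+\kappa\int_{\check Y}\partial_\mu u$. By
\eqref{eq:harm}, we have $\Gamma_0(q\lambda^{n-1})=0$ for all $\lambda$. This
says that $\Gamma_0[\lambda]$ is harmonic for the $W$-invariant Laplacian
defined by $q$. By \eqref{eq:deg} and corollary \ref{cor:walls}, it vanishes
on $\alpha^\perp$ for every simple root $\alpha$.

A harmonic polynomial that vanishes on a hyperplane is odd for the orthogonal
reflection in it. Hence $\Gamma_0[\lambda]$ is anti-invariant under $W$. It
is then the product of $\Delta(\lambda)$ and a $W$-invariant linear form,
which is zero because $G$ is semisimple. This proves \eqref{eq:goal} with
$c=\kappa\mu$, and completes the proof of theorem \ref{thm:main}.
\hfill$\square$

\nnpar{Proof of corollary \ref{cor:orth}.} Let $x_\tau$ be the class of the
Hodge line bundle at $\tau$, so that
$u=(\sum_{\tau\in\Sigma}x_\tau)^{r+1}$. Let $P_{i,\tau}$ be the $i$-th
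elementary symmetric function of the squares of the coordinates of the factor
$\tau$. Then
\[
x_\tau^{m+1}=\sum_{i=1}^{(m+1)/2}(-1)^{i-1}P_{i,\tau}\,x_\tau^{m+1-2i}.
\]
In $H^*(\check X,\QQ)$ we have
$\partial_\mu P_{i,\sigma}=2(-1)^{i-1}x_\sigma^{2i-1}$ for $\sigma\in\Sigma$,
and $\partial_\mu P_{i,\sigma}=0$ otherwise.

So only two kinds of monomials of $u$ contribute to $\mathcal L(u)$. Those
with exponent $m+1$ at $\tau$ and $m$ elsewhere contribute
$2\sum_i\ell_{2i}(\tau,\tau)$. Those with exponents $m+2i$ at $\tau$,
$m+1-2i$ at $\sigma$ and $m$ elsewhere contribute $2\ell_{2i}(\tau,\sigma)$.
Here the unit is $\int_{\check X}\prod x_\tau^m$. The corollary follows by
inserting the multinomial coefficients and using
$[F:\QQ]\,\ell_d(\tau,\tau)\equiv\zeta_F'(d)/\zeta_F(d)$. \hfill$\square$

\end{document}
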